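# The parity of Selmer ranks over number fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Bloch–Kato conjecture modulo 2 for symplectic Galois representations of any dimension over any number field, at all sufficiently large primes of good reduction. In particular, the $p$-parity conjecture holds for every abelian variety over every number field and all but finitely many $p$. Hence finiteness of the Tate–Shafarevich group implies the parity conjecture for all abelian varieties.

## 1. Introduction

Let $p$ be an odd prime. Let $E/\mathbb Q_p$ be a finite extension with integers $\mathcal O$, uniformizer $\varpi$ and residue field $\mathbb F$. The cyclotomic character $\chi$ has Hodge–Tate weight $1$. A Galois representation over a ring $R$ is *symplectic* if it has a perfect alternating equivariant pairing with values in $R(1)$. We write $h^i$ for the dimension of $H^i$.

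Let $K$ be a number field with $r_2$ complex places, and let $V$ be a geometric symplectic representation of $G_K$ over $E$. Its root number is
$$\varepsilon(K,V)=(-1)^{r_2\dim V/2}\,\varepsilon_\infty(V)\prod_{v\nmid\infty}\varepsilon(V_v).$$
Here $\varepsilon(V_v)$ is the root number of the Weil–Deligne representation at $v$. The factor $\varepsilon_\infty(V)$ is $-1$ raised to the sum of the positive Hodge–Tate weights, over all embeddings of $K$. For a motive, $\varepsilon(K,V)$ is the expected sign of the functional equation. Put
$$\Delta(K,V)=(-1)^{h^1_f(K,V)-h^0(K,V)}\,\varepsilon(K,V).$$
This sign is multiplicative in direct sums and invariant under induction. The *$p$-parity conjecture*, which is the Bloch–Kato conjecture modulo 2, says that $\Delta(K,V)=1$.

**Theorem 1.** *For all integers $D\ge1$ and $h\ge0$ there is a constant $C(D,h)$ with the following property. Let $K$ be a number field and $p>C(D,h)$ a prime unramified in $K$. Let $V$ be a symplectic $p$-adic representation of $G_K$, unramified almost everywhere, with $[K:\mathbb Q]\dim V\le D$. Suppose that $V$ is crystalline above $p$, with Hodge–Tate weights in $[-h,h+1]$. Then $\Delta(K,V)=1$.*

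There is no hypothesis of automorphy, regularity or ordinarity, and none on the image of $V$.

**Corollary 2.** *Let $A$ be an abelian variety of dimension $g$ over a number field $K$, with root number $w(A/K)$. Let $p>C(2g[K:\mathbb Q],0)$ be unramified in $K$, and suppose that $A$ has good reduction above $p$. Then*
$$(-1)^{\operatorname{corank}\operatorname{Sel}_{p^\infty}(A/K)}=w(A/K).$$
*If the $p$-primary part of the Tate–Shafarevich group is finite for one such $p$, then $(-1)^{\operatorname{rank}A(K)}=w(A/K)$.*

**Corollary 3.** *The following hold for all but finitely many $p$.*

1. *For a smooth projective variety $X/K$, the $p$-parity conjecture holds for $H^{2i-1}(X_{\bar K},\mathbb Q_p(i))$.*
2. *Let $\Pi_n\boxtimes\Pi_{n+1}$ be a hermitian cuspidal representation of trivial weight over a CM field $F$, as in Disegni–Zhang [DZ]. Then $h^1_f(F,\rho_{\Pi_n}\otimes\rho_{\Pi_{n+1}}(n))$ is odd if and only if $\varepsilon(\frac12,\Pi_n\times\Pi_{n+1})=-1$.*

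Both corollaries follow directly from Theorem 1. The symplectic form comes from a polarization in Corollary 2, and from hard Lefschetz in Corollary 3(1). In Corollary 3(2), the induction to the maximal totally real subfield is symplectic by [BC2].

### Previous results

The $p$-parity conjecture was known in the following main cases:

- elliptic curves over $\mathbb Q$, by work of Monsky, Nekovář, Kim and Dokchitser–Dokchitser [DD1];
- elliptic curves over totally real fields [N1, N3, DD2, GM];
- many classical and Hilbert modular forms [N1, N3, JN, BKNO];
- elliptic curves, and some abelian varieties, with a suitable $p$-isogeny [CFKS, Ces].

It was open for a general elliptic curve over a general number field. In higher dimension the general results are relative: they compare congruent representations or members of a family [N0, PX, N2, N3, GJS]. See [GJS] for a recent survey.

Finiteness of Tate–Shafarevich groups was known to imply the parity conjecture for elliptic curves [DD2], and for principally polarized abelian surfaces under local hypotheses [DM].

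In the setting of Corollary 3(2), Disegni and Zhang prove that the Selmer group is nonzero when the sign is $-1$ and the $p$-adic $L$-function has a simple zero, under ordinarity and further local hypotheses. For large $p$ we need only the sign. Unlike their method, ours does not produce algebraic cycles. We also prove nothing at small primes or at primes of bad reduction.

### Method

By Mazur–Rubin and Nekovář, $\Delta$ depends only on the reduction modulo $p$ and on local data at $p$ (§2). After induction to $\mathbb Q$ the reduction is automatically odd, whatever the signature of $K$. Its symplectic constituents therefore have lifts of regular weight, which are potentially automorphic. Three steps remain.

- We change the weights at $p$ without changing $\Delta$ (§3).
- We raise the level until the Selmer groups of $V$ and $V(-1)$ vanish (§4). This combines the rank lowering of [BD, Zh] with Ramakrishna's method as developed in [FKP]. We use sequences of primes as in [Sw].
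- We show that this vanishing forces the root number to be $+1$ (§5). The idea of deforming a non-tempered automorphic form is due to Skinner–Urban [SU] and Bellaïche–Chenevier [BC1].

Section 5 uses the endoscopic classification for odd orthogonal and metaplectic groups [Art, Ish, GI]. The last inputs to that classification are supplied by the preprints [AGIKMS, HD].

## 2. The defect is local at $p$

Let $F$ be totally real and let $M$ be a symplectic representation of $G_F$ over $\mathbb F$. The Tate pairing on $H^1(F_v,M)$ is symmetric. For Lagrangians $\Lambda,\Lambda'$ of a quadratic space put
$$d(\Lambda,\Lambda')=\dim\Lambda/(\Lambda\cap\Lambda')\in\mathbb Z/2.$$
This vanishes exactly when $\Lambda$ and $\Lambda'$ lie in the same one of the two components of the Lagrangian Grassmannian. In particular $d$ is additive.

Let $T$ be a lift of $M|_{G_{F_v}}$ to $\mathcal O$, and let $\Lambda$ be a subspace of $H^1(F_v,T[1/p])$. Let $\overline\Lambda\subset H^1(F_v,M)$ be the image of the preimage of $\Lambda$ in $H^1(F_v,T)$. Put $\mathcal F(T)=\overline{H^1_f}$.

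If $T$ is symplectic, then $\Lambda\mapsto\overline\Lambda$ takes Lagrangians to Lagrangians and preserves $d$. Indeed, $H^1(F_v,T)/\text{torsion}$ is unimodular, with reduction $\overline0^{\perp}/\overline0$.

We use three known facts.

* **(P1)** [Fl, N1] If $T$ is a global geometric symplectic lift and $V=T[1/p]$, then $h^1_f(F,V)-h^0(F,V)\equiv\dim\operatorname{Sel}_{\mathcal F(T)}(M)-h^0(F,M)\pmod 2$.
* **(P2)** [MR, Theorem 1.4] For Lagrangian Selmer structures, $\dim\operatorname{Sel}_{\mathcal F}(M)-\dim\operatorname{Sel}_{\mathcal F'}(M)\equiv\sum_v d(\mathcal F_v,\mathcal F'_v)\pmod 2$.
* **(P3)** [N2] For $v\nmid p$ and symplectic lifts $T,T'$ of $M|_{G_{F_v}}$, we have $\varepsilon(T[1/p])\,\varepsilon(T'[1/p])=(-1)^{d(\mathcal F(T),\mathcal F(T'))}$.

Now choose local symplectic lifts $T_v$ at all finite places, almost all unramified, and crystalline above $p$. Put
$$\Delta(M,(T_v))=(-1)^{\dim\operatorname{Sel}_{(\mathcal F(T_v))}(M)-h^0(F,M)}\prod_{v\mid p}\varepsilon_\infty(T_v)\prod_{v\nmid p}\varepsilon(T_v[1/p]).$$
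A crystalline symplectic representation has local root number $1$. So by (P1), this sign equals $\Delta(F,V)$ when the $T_v$ come from a global lift. By (P2) and (P3), it does not depend on the $T_v$ with $v\nmid p$. Replacing $T_v$ by $T_v'$ at a place $v\mid p$ multiplies it by
$$(-1)^{d(\mathcal F(T_v),\mathcal F(T'_v))}\,\varepsilon_\infty(T_v)\,\varepsilon_\infty(T'_v).\tag{2.1}$$

**Lemma 2.1.** *Let $T_n\to T$ be a convergent sequence of crystalline representations of $G_{F_v}$ over $\mathcal O$, with fixed weights. A limit of crystalline cocycles for the $T_n$ is crystalline. If the representations are symplectic, then $\mathcal F(T_n)=\mathcal F(T)$ for large $n$.*

*Proof.* Crystalline representations of bounded weights form a closed set [Kis]. Apply this to the extensions defined by the cocycles to get the first claim. By compactness, a class lying in infinitely many $\mathcal F(T_n)$ then lies in $\mathcal F(T)$. All these spaces are Lagrangians of one finite space, so the second claim follows. ∎

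## 3. Changing the weights at $p$

Call a symplectic representation of $G_{F_v}$, with $v\mid p$, of dimension $2m$ *nice* if:

- it is crystalline and potentially diagonalizable in the sense of [BLGGT];
- its weights at every embedding are $a_1>\dots>a_m>1-a_m>\dots>1-a_1$, with $a_m\ge2$;
- no ratio of two of its Frobenius eigenvalues is a root of unity;
- every Frobenius-stable symplectic flag in $D_{\rm cris}$ is in general position with respect to the Hodge filtration.

Niceness is preserved by restriction to finite extensions. It is an open condition in the space of crystalline lifts of given weights, because that space is smooth [Kis, BG].

Assume $p>4h+4$. Call a representation of $G_{\mathbb Q_p}$ *FL* if it is a subquotient of a lattice in a crystalline representation with weights in $[-h,h+1]$. Fontaine–Laffaille theory describes these representations, compatibly with pairings [FL, Boo]. If $T$ is an FL lift of $M$, its weights depend only on $M$. So does $\mathcal F(T)$, which is the group of FL extension classes [BK, §4].

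**Proposition 3.1.** *Let $M$ be a symplectic FL representation of $G_{\mathbb Q_p}$ over $\mathbb F$. After enlarging $E$, it has a symplectic FL lift $T$ and a nice lift $T'$ for which the sign (2.1) is $1$.*

We begin with the irreducible case. An absolutely irreducible FL module has the form $\operatorname{Ind}_L^{\mathbb Q_p}\bar\theta$, where $L$ is unramified and $\theta$ is a crystalline character with weights $a_\tau\in[-h,h+1]$.

If the module is symplectic, the form pairs $\bar\theta$ with its conjugate under an involution $c\neq 1$ of $L$. Let $L_0=L^c$, let $\eta$ be the quadratic character of $L/L_0$, and write $\bar\tau=\tau\circ c$. Then $a_{\bar\tau}=1-a_\tau$. Viewing $\theta$ as a character of $L^\times$, we may choose it so that $\theta|_{L_0^\times}=\eta\chi$. Then $\operatorname{Ind}\theta$ is a symplectic lift.

Let $\Phi=\{\tau:a_\tau>0\}$. For positive multiples $k_\tau$ of $p^{[L:\mathbb Q_p]}-1$, define
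$$\beta=\prod_{\tau\in\Phi}(\tau/\bar\tau)^{k_\tau}:L^\times/L_0^\times\to1+p\mathcal O.$$

**Lemma 3.2.** $d\big(\mathcal F(\operatorname{Ind}\theta),\mathcal F(\operatorname{Ind}\theta\beta^2)\big)=0$.

*Proof.* Consider the symplectic family $\operatorname{Ind}\theta\beta^s$ over $\mathcal O\langle s\rangle$. Its reduction is constant and has no $H^0$ or $H^2$. So its $H^1$ is a free module with a perfect symmetric form. After enlarging $E$, we lift an orthonormal basis of $H^1(\mathbb Q_p,\operatorname{Ind}\bar\theta)$ to an orthonormal basis of this module.

Let $D_s$ be the $(\varphi,\Gamma)$-module of $\theta\beta^s$ over the Robba ring of $L$. We use the elements $t_\tau$ of [KPX, §6.2], and the finiteness and base change theorems of [KPX, §4.4]. There is an identification
$$D_s':=\Big(\prod_{\tau\in\Phi}t_\tau^{k_\tau}\Big)D_s=\Big(\prod_{\tau\in\Phi}t_{\bar\tau}^{k_\tau}\Big)D_{s+1}.$$
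It comes from a fixed trivialization of the module of $\beta$ after inverting $t$. So the two pairings induced on $D'_s$ agree up to a constant, which we scale to be $1$.

For a rank one module $D$, the quotient $D/t_\tau D$ has no cohomology unless the $\tau$-weight of $D$ is zero. The relevant weights are:

- $a_\tau+sk_\tau+i$ for $D_s/D'_s$;
- $1-a_\tau-(s+1)k_\tau+i$ for $D_{s+1}/D'_s$.

Here $\tau\in\Phi$ and $0\le i<k_\tau$. None of these weights vanishes at $s=0$ or $s=1$.

We obtain an isometry $\iota_s:H^1(D_s)\cong H^1(D_s')\cong H^1(D_{s+1})$. It is meromorphic in $s$ and regular at $0$ and $1$. At those two points it preserves $H^1_f(D)=\ker\big(H^1(D)\to H^1(\Gamma,D[1/t])\big)$.

In our basis $\iota_s$ is an orthogonal matrix, so its determinant is a constant $\pm1$. Hence $\det(\iota_1\iota_0)=1$. The Lagrangians $H^1_f$ at $s=0$ and $s=2$ therefore lie in the same component, and so do their reductions. ∎

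*Proof of Proposition 3.1.* Let $I\subset M$ be a maximal isotropic subrepresentation. After enlarging $\mathbb F$, the quotient $I^\perp/I$ is an orthogonal sum of absolutely irreducible symplectic modules. Let $P\subset\mathrm{GSp}(M)$ be the parabolic subgroup stabilizing a composition series of $I$.

*The lift $T$.* Lift the factors of $I$ to FL representations $U_i=\operatorname{Ind}\mu_i$. Lift $I^\perp/I$ to $W=\bigoplus\operatorname{Ind}\theta_j$ as above. Twist the $U_i$ by generic unramified characters congruent to $1$. Then, after inverting $p$:

- the $U_i$ and $W$ have no $H^0$ or $H^2$;
- the graded pieces of the unipotent radical of $P$ have no $H^2$.

Choose a symplectic basis of the Fontaine–Laffaille module of $M$ adapted to both the flag and the Hodge filtration. In this basis the divided Frobenius is an element of $P(\mathbb F)$. Lift it to $P(\mathcal O)$ with the Levi component just chosen. This gives a symplectic FL lift $T$. Its generic fibre $V$ has an isotropic subrepresentation $U$ lifting $I$, with $U^\perp/U=W[1/p]$.

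*Lifts of regular weight.* Replace each $\theta_j$ by $\theta_j\beta_j^2$. Multiply each $\mu_i$ by a crystalline character with large even weights. We can make these changes tend to the trivial character, while arranging that:

- all weights are distinct, and different from $0$ and $1$;
- the weights of each step of the flag exceed those of the next step by at least $2$.

By the vanishing of $H^2$, the map from $P$-valued lifts to Levi-valued lifts is smooth at $T$ on generic fibres. So we get $P$-valued lifts $T_n\to T$ with these Levi components. Write $U_n$ and $W_n$ for their pieces.

The $T_n$ are crystalline, since $H^1=H^1_f$ for a crystalline representation with all weights at least $2$. They become upper triangular over an unramified extension, so they are potentially diagonalizable [BLGGT, Lemma 1.4.3]. Let $b$ be the number of nonpositive weights of $U$. Since all weights changed by even integers,
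$$\varepsilon_\infty(T)\,\varepsilon_\infty(T_n)=(-1)^b.$$

*Comparison of Lagrangians.* For a Lagrangian $\Lambda\subset H^1(W[1/p])$, let $\Lambda^\sharp$ be its preimage in $H^1(U^\perp)\subset H^1(V)$. This is again a Lagrangian. For $T_n$, the space $H^1_f$ is $H^1_f(W_n[1/p])^\sharp$.

Pass to a subsequence along which $H^1_f(W_n[1/p])$ converges to a Lagrangian $\Lambda$. Then $\overline\Lambda=\mathcal F(W_n)$ for large $n$. So Lemma 3.2 gives $d(\Lambda,H^1_f(W[1/p]))=0$.

Since $H^0(V/U^\perp)=0$, a fixed power of $\varpi$ moves every crystalline class of $T_n$ into the image of $H^1(T_n\cap U_n^\perp)$. Limits of such classes therefore lie in $\Lambda^\sharp$. As in Lemma 2.1, it follows that $\mathcal F(T_n)=\overline{\Lambda^\sharp}$ for large $n$. Therefore
$$d(\mathcal F(T_n),\mathcal F(T))=d\big(H^1_f(W[1/p])^\sharp,H^1_f(V)\big)\equiv\dim H^1(U)/H^1_f(U)=b.$$
So the sign (2.1) is $1$ for the pair $T,T_n$.

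Finally, the space of symplectic crystalline lifts is formally smooth over the space of symplectic filtered $\varphi$-modules [Kis, BG]. The last two conditions of niceness are dense open conditions there. Take for $T'$ a nice lift close to $T_n$, and apply Lemma 2.1. ∎

## 4. Removing the Selmer groups

Let $F$ be totally real of degree $d_F$, let $m\ge2$, and let $p\ge 2(2m+1)$. Let $\rho:G_F\to\mathrm{GSp}_{2m}(\mathcal O)$ have multiplier $\chi$ and underlying $E$-space $V$. Call $\rho$ *admissible* if:

* **(A1)** $\bar\rho|_{G_{F(\zeta_p)}}$ is absolutely irreducible, and the image of $\rho$ contains an open subgroup of $\mathrm{Sp}_{2m}(\mathcal O)$;
* **(A2)** $\rho$ is nice at every $v\mid p$, with the same weights at all of them;
* **(A3)** at some place $w\nmid p$ the monodromy operator has rank one;
* **(A4)** $V$ is attached to a regular algebraic self-dual cuspidal representation $\Pi$ of $\mathrm{GL}_{2m}(\mathbb A_F)$.

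Put $\mathfrak g=\mathfrak{sp}(V)$. By [Car], $\Pi$ is tempered, local-global compatibility holds, and $V$ is pure of weight $-1$ at every finite place. For $W\in\{V,V(-1),\mathfrak g\}$, purity gives
$$H^2(F_v,W)=0\ \text{ and }\ H^1(F_v,W)=H^1_f(F_v,W)\quad(v\nmid p),$$
$$H^1_g(F_v,W)=H^1_f(F_v,W)\quad(v\mid p).\tag{4.1}$$
By (A1), the image of $G_{F(\zeta_{p^\infty})}$ is enormous. So the theorem of Newton–Thorne [NT] gives
$$H^1_f(F,\mathfrak g)=0.\tag{4.2}$$
Since $a_m\ge2$, the Greenberg–Wiles formula gives $h^1_f(F,V(-1))=h^1_f(F,V(1))$.

**Proposition 4.1.** *If $\rho$ is admissible, there is an admissible $\rho'$ with $\Delta(F,V')=\Delta(F,V)$ and $H^1_f(F,V')=H^1_f(F,V'(-1))=0$.*

### 4.1. Auxiliary primes

Let $S$ consist of the places above $p$ and the places where $\rho$ ramifies. Fix a nonprincipal ultrafilter on $\mathbb N$. In this section, limits and "almost all $n$" refer to it.

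An *auxiliary prime* $\mathfrak q$ is a sequence of places $q_n\notin S$, with arithmetic Frobenius elements $\gamma_n$, such that $g=\lim\rho(\gamma_n)$ is diagonal and regular. Let $\nu$ be the multiplier of $g$. It is the limit of the norms $|q_n|$. Let $\tau_n$ generate the pro-$p$ tame inertia at $q_n$.

Let $W$ be one of $V(j)$, $\mathfrak g$, $\mathfrak g(1)$, with its natural lattice $X$. For a finite set $Q$ of auxiliary primes put
$$\mathbf H^1(Q,W)=\Big(\varprojlim_r\ \lim_n H^1(G_{F,S\cup Q_n},X/\varpi^r)\Big)[1/p].$$
The inner limit is an ultraproduct of finite groups of bounded order. So local duality, global reciprocity and the Greenberg–Wiles formula all pass to the limit.

For a class $c$, write $c(\gamma)$ and $c(\tau)$ for the limits of the values of representing cocycles at $\gamma_n$ and $\tau_n$. These values identify the local cohomology at $\mathfrak q$ with
$$W/(\gamma-1)W\ \oplus\ W^{\gamma=\nu}.$$
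The class is unramified at $\mathfrak q$ if $c(\tau)=0$. The classes unramified at all of $Q$ form $H^1(G_{F,S},W)$.

**Lemma 4.2.** *For $i=1,2$, let $c_i\in\mathbf H^1(Q,W_i)$ be nonzero, with chosen cocycles, and let $\ell_i$ be a nonzero linear form on $W_i$. Let $g_n\in\operatorname{im}\rho$. There are places $q_n\notin S\cup Q_n$, with Frobenius elements $\gamma_n$, such that $\rho(\gamma_n)\equiv g_n\pmod{\varpi^{4n}}$ and $\ell_i(c_i(\gamma))\ne0$ for $i=1,2$.*

*Proof.* The Lie algebra of $\operatorname{im}\rho$ is reductive and has no invariants on $W_i$. So the groups $H^1(\operatorname{im}\rho,X_i/\varpi^r)$ have bounded exponent. Hence $c_i$ restricts to a nonzero homomorphism $(\ker\rho)^{\mathbb N}\to W_i$. Its image is $G_F$-stable, so it spans the irreducible space $W_i$.

Thus both $\ell_i\circ c_i$ are nonzero homomorphisms from $(\ker\rho)^{\mathbb N}$ to $E$. Start with any sequence in $G_F$ above $(g_n)$. Multiply it by an element of $(\ker\rho)^{\mathbb N}$ that makes both values nonzero. Then apply Chebotarev's theorem for each $n$. ∎

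### 4.2. Proof of Proposition 4.1

Take $j=-1$ if $H^1_f(F,V(-1))\ne0$, and $j=0$ otherwise. Put $W=V(j)$, and suppose $H^1_f(F,W)\neq0$. We construct an admissible $\rho'$ with the same $\Delta$ and with $h^1_f(F,V'(j))<h^1_f(F,W)$. When $j=0$ it will also satisfy $H^1_f(F,V'(-1))=0$. The proposition then follows by iteration.

**Step 1: choice of primes.** Write the diagonal entries of the torus as $t_i$ and $t_{-i}=\nu/t_i$. Choose $\nu\in\mathbb Z_p^\times$ close to $1$, with $\nu\ne1$. Choose a root $\alpha$ and a regular diagonal $g\in\operatorname{im}\rho$ of multiplier $\nu$ as follows:
$$j=0:\quad\alpha=t_1/t_{-1},\ \ t_1=\nu;\qquad\qquad j=-1:\quad\alpha=t_1/t_2,\ \ (t_1,t_2)=(\nu^2,\nu).$$
Take the remaining $t_i$ not to be powers of $\nu$. This is possible by (A1).

Then $\alpha(g)=\nu$, and the root vector $X_\alpha$ has square zero. On $W$, the element $\nu^jg$ has simple eigenvalues $\nu$ and $1$. Their eigenvectors $e$ and $e'$ can be chosen with $X_\alpha e'=e$.

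Choose nonzero classes $c\in H^1_f(F,W)$ and $c^*\in H^1_f(F,W^*(1))$. By Lemma 4.2 there is an auxiliary prime $\mathfrak q$ at which both have nonzero localization, and such that
$$\rho(\gamma_n)\equiv g\,\alpha^\vee(1+\varpi^{2n})\pmod{\varpi^{4n}}.$$
Let $\mathfrak t\subset\mathfrak g$ be the diagonal subalgebra. In the local cohomology of $\mathfrak g$ at $\mathfrak q$, define
$$L_\alpha=\ker(d\alpha|_{\mathfrak t})\oplus EX_\alpha,\qquad L_\alpha^+=\mathfrak t\oplus EX_\alpha.$$
Let $B\subset\mathbf H^1(\{\mathfrak q\},\mathfrak g)$ be the Selmer group with conditions $H^1_f$ at $S$ and $L_\alpha$ at $\mathfrak q$. By (4.2), every nonzero class in $B$ is ramified at $\mathfrak q$, so $\dim B\le1$. By the Greenberg–Wiles formula, the dual Selmer group $B^*$ has the same dimension.

If $B=0$, put $Q=\{\mathfrak q\}$ and $r_n=2n$, and call $\mathfrak q$ the *last prime*.

If $B\ne0$, let $b$ and $b^*$ span $B$ and $B^*$. Put $\alpha'=t_1/t_2$. Choose a regular diagonal $g'\in\operatorname{im}\rho$ of multiplier $\nu$, with $\alpha'(g')=\nu$ and with no eigenvalue a power of $\nu$. By Lemma 4.2, choose $\mathfrak q'$ such that
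$$\rho(\gamma'_n)\equiv g'\alpha'^\vee(1+\varpi^n)\pmod{\varpi^{4n}},\qquad d\alpha'(b(\gamma')_{\mathfrak t})\ne0,\qquad\operatorname{tr}(X_{\alpha'}b^*(\gamma'))\ne0.$$
Put $Q=\{\mathfrak q,\mathfrak q'\}$ and $r_n=n$, and call $\mathfrak q'$ the last prime. Consider a class satisfying the conditions of $B$ away from $\mathfrak q'$, and the condition $L^+_{\alpha'}$ at $\mathfrak q'$. By reciprocity with $b^*$, it is unramified at $\mathfrak q'$. So it lies in $B$.

In both cases we have the following.

> **(∗)** The Selmer group of $\mathfrak g$ with the conditions $L$ at $Q$ is zero. If the condition at the last prime is relaxed to $L^+$, every nonzero class is ramified at $\mathfrak q$.

**Step 2: the new representations.** We choose a family of local lifts at each place of $\Sigma_n=S\cup Q_n$, over a power series ring.

At $v\in S$, the point $\rho|_{G_{F_v}}$ is smooth on the generic fibre of the space of symplectic lifts, taken to be crystalline if $v\mid p$ [BG]. Take a small polydisc centred at this point. It has dimension $\dim\mathfrak g$, plus $m^2[F_v:\mathbb Q_p]$ if $v\mid p$. Its tangent space maps onto $H^1_f(F_v,\mathfrak g)$.

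At $q_n$ take the family
$$\gamma_n\mapsto\kappa\,t\,\kappa^{-1},\qquad\tau_n\mapsto\kappa(1+xX_\alpha)\kappa^{-1}.$$
Here $t$ is diagonal, both $\alpha(t)$ and the multiplier of $t$ equal $|q_n|$, and $\kappa$ runs over a formal slice in $\mathrm{Sp}_{2m}$ transverse to the torus. Centre the family at $\kappa=1$, $x=0$ and some $t\equiv g\pmod{\varpi^{4n}}$. It has $\dim\mathfrak g$ parameters. In the limit its differential is injective, with image $L_\alpha$ in cohomology. Do the same at $q'_n$, if present.

Let $R_n$ classify symplectic deformations of $\bar\rho$ unramified outside $\Sigma_n$, together with symplectic frames at $\Sigma_n$ and points of these families equal to the framed restrictions.

By (A1), the reductions of $\mathfrak g$ and $\mathfrak g(1)$ have no global invariants. So the global framed deformation ring has a presentation over the local ones with $m^2d_F$ more relations than generators [BG, §4]. Hence
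$$R_n=\mathcal O[[z_1,\dots,z_k]]/(f_1,\dots,f_l),\qquad k-l=|\Sigma_n|\dim\mathfrak g.$$
The integers $k$ and $l$ are bounded, so they are constant for almost all $n$.

The reduction of $\rho$ modulo $\varpi^{r_n}$, with trivial frames and the centres of the families, is a zero of $(f_i)$ modulo $\varpi^{r_n}$. Let $J$ be the limit of the Jacobian matrices at these points.

An element of $\ker J$ is a limit of first-order deformations. Its class in $\mathbf H^1(Q,\mathfrak g)$ vanishes by (∗). After inverting $p$, it is therefore determined by the variation of the frames. So $\ker J$ has rank at most $|\Sigma_n|\dim\mathfrak g$, and $J$ has rank $l$.

Hensel's lemma now gives a constant $C_0$ and, for almost all $n$, an $\mathcal O$-point of $R_n$ congruent to the given point modulo $\varpi^{r_n-C_0}$. Let $\rho_n$ be the resulting representation and $V_n$ its space. Then $\rho_n\to\rho$.

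For almost all $n$, the representation $\rho_n$ is admissible:

- Conditions (A1) and (A2) are open.
- Condition (A3) persists because the restriction to inertia is constant near a pure lift [BLGGT, §1.3].
- Condition (A4) follows from the automorphy lifting theorem for potentially diagonalizable representations [BLGGT, Theorem 4.2.1], by quadratic base change and descent.

Moreover $\Delta(F,V_n)=\Delta(F,V)$, by §2 and Lemma 2.1.

**Step 3: the size of the ramification.** The cocycles $\varpi^{C_0-r_n}(\rho_n\rho^{-1}-1)$, taken modulo $\varpi^{r_n-C_0}$, define a class $\phi\in\mathbf H^1(Q,\mathfrak g)$.

Away from the last prime, $\rho$ agrees with the centre of the local family modulo $\varpi^{2r_n}$. So $\phi$ satisfies the Selmer conditions there. At the last prime, the two differ by the value of the coroot at $1+\varpi^{r_n}$. So there $\phi$ lies in $L^+$ but not in $L$.

Thus $\phi\ne0$, and by (∗) it is ramified at $\mathfrak q$. If $x_n$ is the parameter $x$ of $\rho_n$ at $q_n$, this says
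$$\operatorname{ord}_\varpi(x_n)=r_n+O(1).\tag{4.3}$$

**Step 4: the Selmer group shrinks.** Let $X_n\subset V_n(j)$ be the natural lattice. The module $H^1_f(F,X_n)$ is saturated in the torsion-free module $H^1(G_{F,\Sigma_n},X_n)$. So its limit is a subspace $\mathcal L\subset\mathbf H^1(Q,W)$ of dimension $\lim h^1_f(F,V_n(j))$.

By Lemma 2.1 and (4.1), classes in $\mathcal L$ satisfy the Bloch–Kato conditions at $S$. The local cohomology of $W$ at $\mathfrak q'$ is zero. By reciprocity with $c^*$, classes in $\mathcal L$ are unramified at $\mathfrak q$. Hence $\mathcal L\subset H^1_f(F,W)$.

Let cocycles $y_n$ with values in $X_n$ represent an element of $\mathcal L$, and put $q=|q_n|$. The relation $\gamma_n\tau_n=\tau_n^q\gamma_n$ gives
$$\Big(\gamma_n-\sum_{i=0}^{q-1}\tau_n^i\Big)y_n(\tau_n)=(\tau_n^q-1)\,y_n(\gamma_n).$$
Take the $e$-coordinate in the eigenbasis of $\gamma_n$, and let $\lambda_n$ be the corresponding eigenvalue. We get
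$$(\lambda_n-q)\,y_n(\tau_n)_e-\binom q2x_n\,y_n(\tau_n)_{e'}=q\,x_n\,y_n(\gamma_n)_{e'}.$$
We have $\lambda_n\equiv q\pmod{\varpi^{r_n-C_0}}$, so $(\lambda_n-q)/x_n$ is bounded by (4.3). Also $y_n(\tau_n)\to0$. Dividing by $x_n$ gives $y_n(\gamma_n)_{e'}\to0$.

So every class in $\mathcal L$ is locally trivial at $\mathfrak q$. The class $c$ is not. Hence $\dim\mathcal L<h^1_f(F,W)$.

Finally, suppose $j=0$. Then $\nu$ is not an eigenvalue of the limiting Frobenius on $V(-1)$ at any prime of $Q$. So the limit of the groups $H^1_f(F,V_n(-1))$ is unramified at $Q$. It therefore lies in $H^1_f(F,V(-1))=0$. In both cases, almost every $\rho_n$ can serve as $\rho'$. ∎

## 5. Vanishing of the Selmer groups forces root number $+1$

**Theorem 5.1.** *Let $\rho$ be admissible, with $H^1_f(F,V)=H^1_f(F,V(-1))=0$. Then $\varepsilon(F,V)=1$.*

Suppose to the contrary that $\varepsilon(\frac12,\Pi)=\varepsilon(F,V)=-1$. The archimedean parameters of $\Pi$ show that it is of symplectic type. We fix an isomorphism $\overline{\mathbb Q}_p\cong\mathbb C$ and enlarge $E$ freely.

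### 5.1. Odd orthogonal groups

We use the following facts from [Art, Ish]. See also [Shin] for infinitesimal characters, and [Mou, DHKM] for supercuspidal supports.

Over a local field, the representations of the forms of $\mathrm{SO}_{2k+1}$ with a given parameter correspond to the characters $\langle\,\cdot\,,\pi_v\rangle$ of its component group. The value $\langle-1,\pi_v\rangle$ is the normalized Hasse invariant of the form. This invariant is $1$ for the split form, $-1$ for the nonsplit $p$-adic form, and $(-1)^{k(k+1)/2}$ for the compact real form. The semisimplified Weil representation underlying a parameter depends only on the supercuspidal support.

Every automorphic representation of a definite $\mathrm{SO}_{2k+1}$ over $F$ has an Arthur parameter $\boxplus_i\Pi_i[d_i]$. It is compatible with Satake parameters and infinitesimal characters. If all $d_i=1$, the automorphic representations with this parameter are the members $\bigotimes\pi_v$ of the adelic $L$-packet such that
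$$\prod_v\langle-1_{\Pi_i},\pi_v\rangle=1\quad\text{for all }i.\tag{5.1}$$
Here $-1_{\Pi_i}$ acts by $-1$ on the summand $\Pi_i$ and by $1$ on the others. We need two values of the local signs.

* **(S1)** If $\Pi_{i,v}$ is unramified, then $\langle-1_{\Pi_i},\pi_v\rangle=1$. Indeed, $-1_{\Pi_i}$ then lies in a torus centralizing the parameter.
* **(S2)** For the compact real form, the sign is $-1$ on the two-dimensional summand with the smallest infinitesimal character.

To check (S2), recall that all simple roots are noncompact for the generic discrete series. The compact form is the twist by the element $t$ of the compact torus on which every simple root is $-1$. The sign in question is the value at $t$ of the short simple root.

### 5.2. A non-tempered automorphic representation

If $d_F$ is odd, put $U=\varnothing$. If $d_F$ is even, put $U=\{u\}$, where $u\nmid 2p$ is a place at which $\Pi$ is unramified. Enlarge $S$ to contain $U$ and the places above $2$.

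**Proposition 5.2.** *There are a definite group $G=\mathrm{SO}_{2m+3}$, split at the finite places outside $U\cup\{w\}$, and an automorphic representation $\pi$ of $G$ with the following properties.*

1. *At each real place its infinitesimal character is $(a_1-\frac12,\dots,a_m-\frac12,\frac12)$.*
2. *At each finite $v\notin U$, the representation $\pi_v$ is the Langlands quotient of $|\cdot|^{1/2}\rtimes\pi^\circ_v$, where $\pi^\circ_v$ is tempered with parameter $\Pi_v$.*

*Proof.* All quadratic spaces here have trivial discriminant. So a definite real space of dimension $2k+1$ has sign $(-1)^k$. Fix an additive character $\psi$ of $\mathbb A_F/F$.

Choose a totally negative $b\in F^\times$ which is a square at every place of $S$, and let $\chi_b$ be its quadratic character. Twisting by $\chi_b$ changes the local root number only at finite $v\notin S$, where the factor is $\chi_{b,v}(-1)^m$. By the product formula,
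$$\varepsilon(\tfrac12,\Pi\otimes\chi_b)=-(-1)^{md_F}.$$

We define a member $\tilde\pi$ of the adelic packet of $\mathrm{Mp}_{2m}$ with parameter $\Pi\otimes\chi_b$ relative to $\psi_b$. Each local component is the theta partner of a representation of a form of $\mathrm{SO}_{2m+1}$. We take the compact form at real places and the split form at finite $v\neq w$. At $w$ we take the form with Hasse invariant
$$e_w=-(-1)^{md_F+d_Fm(m+1)/2}.$$
Both signs are available at $w$. Indeed, by (A3) the parameter $\Pi_w$ has an irreducible symplectic summand of multiplicity one.

The product of the Hasse invariants is now $\varepsilon(\frac12,\Pi\otimes\chi_b)$. This is exactly the condition in the multiplicity formula of Gan–Ichino [GI, Theorem 1.4]. So $\tilde\pi$ is automorphic, and it is cuspidal because its parameter is generic [GI].

At finite $v$, the representation $\tilde\pi_v$ is also the $\psi$-partner of a tempered $\pi_v^\circ$ with parameter $\Pi_v$, on the same form. This is clear for $v\in S$. Outside $S$ the packet is a single principal series.

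Let $\mathsf Q$ be the definite space of dimension $2m+3$ whose Hasse invariant is $e_w$ at $w$, $-1$ at $U$, and $1$ at the other finite places. It exists because
$$(-1)^{d_F(m+1)(m+2)/2}\,e_w\,(-1)^{|U|}=-(-1)^{d_F+|U|}=1.$$
Put $G=\mathrm{SO}(\mathsf Q)$. The local $\psi$-theta lifts of $\tilde\pi$ to $G$ are as follows.

- *At finite $v\notin U$.* The lift is one step up the Witt tower from $\pi^\circ_v$. It is the stated Langlands quotient [GS, AG].
- *At $u$.* The representation $\tilde\pi_u$ is a unitary principal series. So it first occurs in the split tower in dimension $2m+1$. By the conservation relation [SZ], it occurs in the other tower in dimension $2m+3$.
- *At a real place.* Since $b<0$, the representation $\tilde\pi_v$ is a $\psi$-lift from a definite form of dimension $2m+1$ with the same sign as $\mathsf Q_v$. The highest weight there is $\lambda_i=a_i-(m+1-i)\ge1$. By [KV], $\tilde\pi_v$ is then also the lift from $\mathsf Q_v$ of the highest weight $(\lambda_1-1,\dots,\lambda_m-1,0)$. This weight has the stated infinitesimal character.

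The space $\mathsf Q$ is anisotropic. The Rallis inner product formula [GQT, §11] expresses the norm of a global theta lift as a nonzero multiple of a partial $L$-value $L^{S'}(\frac32,\Pi)$, times finitely many local integrals of matrix coefficients.

The $L$-value is nonzero by absolute convergence. At a finite place, the local integral is not identically zero because the local lift is nonzero [GQT, §11]. At a real place it is not identically zero by Schur orthogonality, since $\tilde\pi_v$ is a square-integrable direct summand of the Weil representation. So the global lift $\pi$ is nonzero. ∎

### 5.3. Controlling monodromy

Let $v\in S\setminus U$ with $v\nmid p$. Fix a compact open subgroup $K_v$ with $\pi_v^{K_v}\ne0$. Let $N_0$ be the monodromy operator of the tempered parameter $\Pi_v\oplus\mathrm{St}$, where $\mathrm{St}$ is the two-dimensional Steinberg parameter. Call a parameter *large* if its monodromy $N$ satisfies $\operatorname{rk}N^i\ge\operatorname{rk}N_0^i$ for all $i$.

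**Lemma 5.3.** *There is $f_v\in\mathcal H=\mathcal H(G(F_v),K_v)$ which is nonzero on $\pi_v$ and kills every tempered representation with large parameter.*

*Proof.* Consider the representations $\operatorname{Ind}_P^G\xi$ with nonzero $K_v$-invariants, where $\xi$ is an essentially square-integrable representation of a Levi subgroup and has large parameter. They form finitely many families under unramified twist. Every tempered representation with large parameter and nonzero $K_v$-invariants is a constituent of one of them.

We claim that $\pi_v$ is not. If it were, the parameter of $\xi$ would have the same Weil semisimplification as $\Pi_v\oplus\mathrm{St}$. For a pure parameter, every power of $N$ has maximal rank between the Frobenius weight spaces. Largeness forces the same for the parameter of $\xi$, which is therefore pure. Then $\xi$ is unitary and $\pi_v$ is tempered. This contradicts Proposition 5.2.

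Let $\mathcal N$ be the direct sum of the $K_v$-invariants of these universal families. Both $\mathcal H$ and $\mathcal N$ are finite modules over the centre of $\mathcal H$, which is noetherian. So $\mathcal H/\operatorname{Ann}\mathcal N$ embeds in a finite power of $\mathcal N$. Each of its simple modules is therefore a constituent of a member of one of the families. Hence $\operatorname{Ann}\mathcal N$ does not kill $\pi_v^{K_v}$, and we can choose $f_v$ in it. ∎

Put $f=\bigotimes_v f_v$.

### 5.4. Two $p$-adic families

For each $v\mid p$, choose a Frobenius-stable symplectic flag in $D_{\rm cris}(V)$. By (A2), it gives a triangulation $\mathrm{Fil}_\bullet$ of the $(\varphi,\Gamma)$-module $D(V)$, with weights in decreasing order.

The representation $\pi_v$ is a summand of a representation unitarily induced from a character of $\mathrm{GL}_1^m\times\mathrm{SO}_3$. So its Iwahori invariants contain an Atkin–Lehner eigenvector whose refinement begins with the first $m$ steps of this flag.

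Put $a_{m+1}=1$ and $a_i(s)=a_i+(m+2-i)s$. Consider the line of weights with infinitesimal characters $(a_i(s)-\frac12)_i$. Take a tame level that is hyperspecial outside $S$, equals $K_v$ at the places of §5.3, and fixes a nonzero vector of $\pi$.

The theory of overconvergent forms [Loe] gives a finite projective module $\mathcal M$ of forms of bounded slope, over a small disc around $s=0$. It has commuting actions of the tame Hecke algebra and the Atkin–Lehner algebra. Its fibre $\mathcal M_0$ contains our refined vectors in $\pi$. Its fibres at all large, sufficiently divisible integers $s$ consist of classical forms.

The submodule $f\mathcal M$ is torsion-free and surjects onto $f\mathcal M_0$. Its fibre at $s$ is $f\mathcal M_s$ for all but finitely many $s$. So the spherical and Atkin–Lehner operators on $f\mathcal M$ define a curve through the point of $\pi$. Normalizing a branch, we obtain:

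- a pointed disc $(Y,y_0)$, with a nonconstant function $s$ vanishing at $y_0$;
- a set $Z\subset Y$, accumulating at $y_0$, of points where $s$ is a large and sufficiently divisible integer;
- for each $z\in Z$, an automorphic representation $\pi_z$ of $G$ with $f\pi_z\ne0$.

We will shrink $Y$, replace it by finite covers, and remove finitely many points from $Z$, without comment.

The gaps in the infinitesimal character of $\pi_z$ exceed $1$, so its Arthur parameter has all $d_i=1$. Therefore $\pi_z$ is tempered, and it has a Galois representation $r_z$ satisfying local-global compatibility [Car]. The traces of the $r_z$ interpolate to a continuous pseudocharacter on $Y$ [BC1, §7.5]. Its value at $y_0$ is the trace of $V\oplus1\oplus\chi$.

At $v\mid p$, the Frobenius slopes of $r_z$ stay within a bounded distance of the Hodge slopes, while the gaps between the weights tend to infinity. Hence $r_z$ is crystalline with distinct Frobenius eigenvalues, and weak admissibility makes its refinement non-critical. The first $m$ parameters of the resulting triangulation are the values at $z$ of analytic characters $\delta_1,\dots,\delta_m$ of $F_v^\times$. On units, $\delta_i$ is the $a_i(s)$-th power of the norm. At $y_0$ the $\delta_i$ are the parameters of $\mathrm{Fil}_m D(V)$.

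We also need a second family. Let $G^\circ$ be the definite form of $\mathrm{SO}_{2m+1}$ that is split at all finite places other than $w$. By (A3) and (5.1), it has an automorphic representation with parameter $\Pi$. Apply the same construction to it, with the weights $a_1(s),\dots,a_m(s)$, with no operator $f$, and with hyperspecial level at $U$. After a finite cover, both families live on the same $Y$.

The second family gives a symplectic deformation $\mathcal V^\circ$ of $V$ over $Y$. For $z\in Z$, its fibre $V_z$ has monodromy group containing $\mathrm{Sp}_{2m}$. Indeed, $\mathfrak{sp}(V_z)$ remains absolutely irreducible, and the weights are regular. So $V_z$ comes from a cuspidal representation $\Pi_z$, which is unramified at $U$.

### 5.5. The first family splits

**Lemma 5.4.** *For $z\in Z$ we have $r_z=V_z\oplus\sigma_z$, with $\dim\sigma_z=2$.*

*Proof.* After a finite cover, the pseudocharacter is the trace of a generically semisimple representation $\mathcal V\oplus\mathcal V'$ on free $\mathcal O(Y)$-modules. Here $\mathcal V$ is the generically absolutely irreducible constituent whose fibre at $y_0$ has $V$ as a constituent.

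Following Ribet, we choose the lattice $\mathcal V$ so that $V$ is the only irreducible quotient of $\mathcal V_{y_0}$. To do this, work over the completed local ring at $y_0$. Lift to the image of the group algebra the idempotent that is $1$ on $V$ and $0$ on $1$ and $\chi$. Then take the sublattice generated by its image.

*Partial triangulation.* Fix $v\mid p$, and let $\mathcal D=D(\mathcal V\oplus\mathcal V')$. We construct saturated submodules $\mathcal D_1\subset\dots\subset\mathcal D_m$ of $\mathcal D$, with graded pieces $\mathcal R(\delta_i)$. They will have two properties:

- $\mathcal D_i$ specializes to the $i$-th step of the triangulation at points of $Z$;
- the fibre of $\mathcal D_i$ at $y_0$ maps isomorphically onto $\mathrm{Fil}_iD(V)$.

Suppose $\mathcal D_{i-1}$ has been constructed. At each $z\in Z$, the module $(\mathcal D/\mathcal D_{i-1})(\delta_i^{-1})$ has one-dimensional $H^0$. By [KPX, §4.4], there is a map $\mathcal R(\delta_i)\to\mathcal D/\mathcal D_{i-1}$ that is nonzero at $y_0$.

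The Frobenius eigenvalues of $V$ are distinct. By purity they differ from those of $1$ and $\chi$. So at $y_0$ this map induces an isomorphism onto $\mathrm{Fil}_i/\mathrm{Fil}_{i-1}$. In particular it is saturated at $y_0$. It is then saturated near $y_0$, because Frobenius reduces this condition to one closed annulus. This defines $\mathcal D_i$.

*The rank of $\mathcal V$ is $2m$.* Otherwise $\mathcal V_{y_0}$ has a nonsplit quotient
$$0\to\mu\to X\to V\to0,\qquad\mu\in\{1,\chi\}.$$
This gives a nonzero class in $H^1(G_{F,S},V(j))$, with $j=-1$ or $j=0$.

At $v\mid p$, the submodule $\mathrm{Fil}_m$ lifts to $D(X)$. Since $\mathrm{Fil}_m$ is Lagrangian, the class comes locally from $H^1(\mathrm{Fil}_m(j))$. All weights of $\mathrm{Fil}_m(j)$ are positive, because $a_m\ge2$. So the class is de Rham. By (4.1) it lies in $H^1_f(F,V(j))$, which is zero by hypothesis. This is a contradiction.

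*$\mathcal V$ and $\mathcal V^\circ$ have the same trace.* The representation $\mathcal V^*(1)$ is also a constituent that specializes to $V$. So $\mathcal V$ is a symplectic deformation of $V$.

The partial triangulation above applies to both $\mathcal V$ and $\mathcal V^\circ$. The resulting flags are isotropic, because at $y_0$ there is no nonzero map $\mathcal R(\delta_i\delta_{i'})\to\mathcal R(\chi)$ for $i,i'\le m$. Taking orthogonal complements gives full triangulations. Their parameters agree on units.

Let $y$ be a coordinate at $y_0$, and suppose the two deformations agree modulo $y^r$. Their triangulations then agree modulo $y^r$, since the Frobenius eigenvalues of $V$ are distinct.

Their difference modulo $y^{r+1}$ is a class in $H^1(G_{F,S},\mathfrak g)$. At $v\mid p$ it defines a trianguline first-order deformation of $V$ whose parameters vary only by unramified characters. Such a deformation is de Rham, because the weights decrease strictly along the triangulation. By (4.1) and (4.2) the class vanishes.

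By induction, the two traces agree in the completed local ring at $y_0$, and hence on $Y$. ∎

**Lemma 5.5.** *The Arthur parameter of $\pi_z$ is $\Pi_z\boxplus\Xi_z$, with $\Xi_z$ cuspidal on $\mathrm{GL}_2$.*

*Proof.* All summands of the parameter have even dimension, and $V_z$ is irreducible. So it suffices to show that the parameter is not cuspidal. Suppose it is. Then by [PT], some member $r_{z,\lambda}$ of its compatible system is absolutely irreducible.

Since $m\ge2$, the monodromy group of $r_z=V_z\oplus\sigma_z$ contains $\mathrm{Sp}(V_z)\times1$. Also $\sigma_z$ has distinct Hodge–Tate weights. So the weights of a maximal torus on $r_z$ have the form $\omega\pm\epsilon_i$, with $\epsilon_1,\dots,\epsilon_{m+1}$ linearly independent. In particular they are distinct, and each is a vertex of their convex hull. The same holds for $r_{z,\lambda}$, because formal characters are independent of $\lambda$ [Ser].

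Let $H$ be the monodromy group of $r_{z,\lambda}\oplus V_{z,\lambda}$, and let $T$ be a maximal torus of $H$. Every weight of $r_{z,\lambda}$ is extremal in its $H^0$-constituent, and $H$ permutes these constituents transitively. So $N_H(T)$ acts transitively on the weights of $r_{z,\lambda}$.

On the other hand, the characteristic polynomial on $V_{z,\lambda}$ divides the one on $r_{z,\lambda}$ at almost every Frobenius element. It therefore does so at every element of $H$. So the weights of $V_{z,\lambda}$ form a proper nonempty $N_H(T)$-stable subset of the weights of $r_{z,\lambda}$. This is a contradiction. ∎

### 5.6. Proof of Theorem 5.1

We compute the sign $\langle-1_{\Xi_z},\pi_{z,v}\rangle$ at every place.

- *At a real place*, $\Xi_z$ has the smallest infinitesimal character. The sign is $-1$ by (S2).
- *At finite $v\notin S$, and at $v\mid p$*, the representation $\Xi_{z,v}$ is unramified. The sign is $1$ by (S1).
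- *At $v\in S\setminus U$ with $v\nmid p$*, traces on inertia are constant in both families. So inertia acts unipotently on $\sigma_z$. By semicontinuity, the powers of the monodromy of $V_z$ have ranks at least those for $V$. If $\sigma_z$ had nonzero monodromy, then $\pi_{z,v}$ would have large parameter and $f_v$ would kill it. So $\Xi_{z,v}$ is unramified, and the sign is $1$.
- *At $u\in U$*, the representation $\Pi_{z,u}$ is unramified. By (S1), the sign equals $\langle-1,\pi_{z,u}\rangle=-1$.

The product of these signs is $(-1)^{d_F+|U|}=-1$. This contradicts (5.1). ∎

Combining Proposition 4.1 with Theorem 5.1 gives the following.

**Corollary 5.6.** *If $\rho$ is admissible, then $\Delta(F,V)=1$.*

## 6. Proof of Theorem 1

We take $C(D,h)$ larger than $4h+4$, $2(D+1)$ and $D(2h+1)+1$. We also take it large enough for [FKP, Theorem A] to apply over $\mathbb Q$ to $\mathrm{GSp}_{2m}$, for all $2m\le D$. By induction from $K$ to $\mathbb Q$, we may assume $K=\mathbb Q$.

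**Step 1: reduction modulo $p$.** Let $T_0\subset V$ be maximal among the stable lattices on which the form is integral. Then $\varpi T_0^\vee\subset T_0$. After enlarging $E$, the lattice $T_0+\varpi^{1/2}T_0^\vee$ is self-dual.

Let $I$ be a maximal isotropic subrepresentation of its reduction. In a symplectic basis adapted to $I\subset I^\perp$, rescale the three blocks by $\varpi^{\pm1/3}$, $1$ and $\varpi^{\mp1/3}$, enlarging $E$ again. We obtain a self-dual stable lattice with reduction
$$M=(I\oplus I^*(1))\perp M_1\perp\dots\perp M_r.$$
We may assume that the $M_i$ are absolutely irreducible and symplectic. All the summands are FL at $p$.

Each summand has local lifts at every prime. At $\ell\ne p$ this follows from [CHT, Boo], and at $p$ from Fontaine–Laffaille theory. Define $\Delta$ of each summand as in §2, using an FL lift at $p$. By §§2–3 this is independent of choices, and
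$$\Delta(\mathbb Q,V)=\Delta(I\oplus I^*(1))\prod_i\Delta(M_i).$$

**Step 2: the hyperbolic summand.** Use local lifts of the form $\tilde I_\ell\oplus\tilde I_\ell^*(1)$. Suppose $I$ has $b^+$ positive and $b^-$ nonpositive weights, with sum $a$. Let $c^\pm$ be the dimensions of the eigenspaces of complex conjugation on $I$.

By the Greenberg–Wiles formula, the Selmer factor in $\Delta$ is $(-1)^{b^+-c^+}$. The factor $\varepsilon_\infty$ is $(-1)^{a+b^-}$. The root number at $\ell\ne p$ is $(\det\tilde I_\ell)(-1)$. By reciprocity for $\det I$, the product of these root numbers is $(-1)^{a+c^-}$. Since $b^++b^-=c^++c^-$, we get $\Delta(I\oplus I^*(1))=1$.

**Step 3: summands of dimension two.** By Serre's conjecture [KW], such an $M_i$ is the reduction of the self-dual twist of the representation attached to a newform. The form can be taken to have trivial character, level prime to $p$, and weight at most $2h+2$.

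Nekovář proved the $p$-parity conjecture for newforms of even weight and trivial character with irreducible residual representation [N1, Theorem B]. So $\Delta(M_i)=1$.

**Step 4: summands of dimension $2m\ge4$.** Write $M$ for such a summand. We first check that $M$ remains absolutely irreducible over $\mathbb Q(\zeta_p)$.

Otherwise $M\cong M\otimes\bar\chi^b$ for some $0<b<p-1$. Taking determinants shows that $p-1$ divides $2mb$. So both $b$ and $p-1-b$ exceed $2h+1$. Comparing the characters of tame inertia at $p$ gives, for some $f\ge 1$,
$$\sum_{i=0}^{f-1}(a_i-a_i'+b)\,p^i\equiv0\pmod{p^f-1},\qquad a_i,a_i'\in[-h,h+1].$$
Every digit lies strictly between $0$ and $p-1$, so this is impossible.

Now choose local lifts of $M$ as follows.

- At $p$, take the nice lift $T'$ of Proposition 3.1.
- Choose a prime $\ell\equiv1\pmod p$ at which $M$ is trivial. There take the orthogonal sum of a two-dimensional Steinberg lift and an unramified lift on which Frobenius acts by $\sqrt\ell$. This lift is pure, with monodromy of rank one.
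- At the other ramified primes, take any symplectic lifts.

Complex conjugation has multiplier $-1$, so $M$ is odd as a $\mathrm{GSp}_{2m}$-valued representation. By [FKP, Theorem A], after enlarging $E$, there is a geometric symplectic lift $\rho$ of $M$ whose image contains an open subgroup of $\mathrm{Sp}_{2m}(\mathcal O)$. At the chosen primes it lies on the same components as our local lifts, and it is as close to them as we wish.

So $\rho$ satisfies (A1)–(A3). Let $V_\rho$ be its space. By §2, Lemma 2.1 and Proposition 3.1,
$$\Delta(M)=\Delta(\mathbb Q,V_\rho).$$

By [BLGGT, §4.5], $\rho$ becomes automorphic over a totally real Galois extension $F'/\mathbb Q$. We may take $F'$ linearly disjoint from the field cut out by $M$ and $\bar\chi$. By solvable descent, $\rho|_{G_F}$ is admissible for every subfield $F\subset F'$ with $\operatorname{Gal}(F'/F)$ solvable.

We finish with an induction argument of the kind Taylor used for $L$-functions. By Solomon's induction theorem, there are such subfields $F_i$ and integers $n_i$ with
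$$\mathbf 1=\sum_i n_i\operatorname{Ind}_{F_i}^{\mathbb Q}\mathbf 1$$
as virtual representations of $\operatorname{Gal}(F'/\mathbb Q)$. Tensor this relation with $V_\rho$ and apply Corollary 5.6:
$$\Delta(\mathbb Q,V_\rho)=\prod_i\Delta(F_i,V_\rho)^{n_i}=1.$$
Every factor in Step 1 is therefore $1$, and Theorem 1 follows. ∎
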